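# Bounding density fluctuations in a lattice fluid at a hydrophobic surface: a proof of critical drying

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using correlation inequalities in the grand canonical ensemble, we prove that the three-dimensional lattice gas dries critically at a 9-3 substrate, at every temperature below $T_c$. The transition lies exactly at zero substrate attraction $\epsilon$, and $1+\cos\theta$ is bounded between multiples of $\epsilon/\ln^{10}(1/\epsilon)$ and $\epsilon/\ln^{2}(1/\epsilon)$. The thickness of the vapor film lies between two powers of $\ln(1/\epsilon)$, and the peak of the local compressibility $\chi(z)$ grows at least as $1/\epsilon$ on a logarithmic average. In a system of lateral size $L$ the apparent drying point scales as $L^{-2}$, up to logarithms. These exponents were previously predictions of approximate theories, and the last conflicts with simulation estimates.

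---

A liquid drop beads up as its attraction to the substrate is weakened, and at the drying point its contact angle $\theta$ reaches $180^\circ$. If this is a surface critical point, the large density fluctuations seen in water near hydrophobic surfaces have a simple explanation. Evans and Wilding [1] made this proposal after simulating SPC/E water at a 9-3 wall. They measured the local compressibility [2]

$$\chi(z)=(\partial\rho(z)/\partial\mu)_T, \tag{1}$$

where $\rho(z)$ is the density at distance $z$ from the wall and $\mu$ is the chemical potential. On weakening the wall, its peak rose to nearly a hundred times the bulk value, and $\cos\theta$ appeared to meet $-1$ with zero slope. The evidence came from a box 20 Å wide.

Later studies [3–6] made the picture quantitative for fluids with short-ranged interactions at a wall with a $z^{-3}$ tail. Binding potential, density functional and approximate renormalization group calculations place drying at zero wall strength $\epsilon$, consistent with older arguments [7]. For the film thickness $l$ and the contact angle they give

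$$l\sim\ln(1/\epsilon),\qquad 1+\cos\theta\sim\epsilon/\ln^2(1/\epsilon). \tag{2}$$

Up to logarithms, they also give $\chi(l)\sim1/\epsilon$ and a parallel correlation length exponent $\nu_\parallel=1/2$. However, three dimensions is the marginal case for these approximations, and finite-size scaling of Lennard-Jones simulations yields a value of $\nu_\parallel$ more than twice as large [3,4].

To our knowledge, rigorous work has not decided the matter. Fröhlich and Pfister [8] established wetting by a contact field in the Ising model, and Bissacot and Maia [9] treated fields decaying as a power. Neither gives the exponents in three dimensions. Detailed results on film thickness concern very low temperatures, where the interface is rigid [10], or models in which it is replaced by a height function [11].

In this Letter we prove critical drying for a microscopic three-dimensional fluid along its entire coexistence curve, without assuming an interfacial Hamiltonian. We choose the lattice gas. It is a standard coarse-grained model of water, provided the temperature is high enough for its interface to be rough [12], so it is important not to be restricted to low temperatures.

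We set $k_BT$ and the lattice spacing to unity. Particles occupy the layers $z\ge1$ of the simple cubic lattice, and nearest neighbors attract with energy $4J$. The wall exerts the potential $-\epsilon v(z)$, with $v(z)=z^{-3}-\frac{2}{15}z^{-9}$. Write $\sigma_x=\pm1$ for an occupied or empty site. At coexistence, $\mu=-12J$, the Boltzmann weight is

$$\exp\Big[J\sum_{\langle xy\rangle}\sigma_x\sigma_y+\sum_xg_{z(x)}\sigma_x\Big],\qquad g_z=\tfrac12\epsilon v(z), \tag{3}$$

with $\sigma=-1$ in layer $0$. We fix any $T<T_c$. The coexisting densities are $\rho_{l,v}=(1\pm m^*)/2$, where $m^*>0$ is the spontaneous magnetization. Positive constants $c,C$ depend only on $T$ and may change from line to line.

Our geometry is a laterally periodic $L\times L\times D$ slit, with $L$ even. The floor $z=0$ carries spin $a$ and the ceiling $z=D+1$ carries spin $b$. For general layer fields $g$, let $F_D^{ab}(g)=L^{-2}\ln Z_D^{ab}(g)$, and let $m^{ab}(z;g)=\partial F_D^{ab}/\partial g_z$ be the mean spin in layer $z$. The wall-liquid and wall-vapor systems are $ab=-+$ and $ab=--$. Define

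$$\tau_D=F^{++}_D(0)-F_D^{-+}(0),\qquad \Phi_D(g)=F_D^{-+}(g)-F_D^{--}(g), \tag{4}$$

so that $\Phi_D(0)=-\tau_D$.

The thermodynamic limit means $L\to\infty$ followed by $D\to\infty$, and our bounds hold for every limit point. In this limit $\tau_D$ tends to the vapor-liquid tension $\gamma_{vl}$, which is positive for all $T<T_c$ [13]. Bulk and ceiling terms cancel in $\Phi_D$ by symmetry, so Young's equation reads

$$\gamma_{vl}\cos\theta=\gamma_{wv}-\gamma_{wl}=\lim\Phi_D(g). \tag{5}$$

In particular $\theta=180^\circ$ at $\epsilon=0$. The profiles $\rho(z)$ and $\chi(z)$ refer to the wall-liquid system.

**Theorem.** *Let $T<T_c$ and $\kappa=e^{1+12J}/J$. In the thermodynamic limit, for all sufficiently small $\epsilon>0$:*

*(i) The contact angle obeys*

$$\frac{c\,\epsilon}{\ln^{10}(1/\epsilon)}\le1+\cos\theta\le\frac{C\,\epsilon}{\ln^{2}(1/\epsilon)}. \tag{6}$$

*(ii) For every $z\geq1$,*

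$$\rho_l-C\epsilon^{-1}e^{-cz^{1/5}}\le\rho(z)\le\rho_v+2\epsilon\kappa^z. \tag{7}$$

*(iii) For each fixed small $\epsilon_0>\epsilon$,*

$$\int_\epsilon^{\epsilon_0}\max_z\chi(z;\epsilon')\,d\epsilon'\ge c\ln(1/\epsilon)-C(\epsilon_0). \tag{8}$$

*Moreover, each sufficiently distant layer has $\chi(z;\epsilon')\ge c/[\epsilon'\ln^5(1/\epsilon')]$ at some $\epsilon'$ with $c\ln(1/\epsilon')\le z\le C\ln^5(1/\epsilon')$.*

*For finite slits:*

*(iv) Let $L\to\infty$ with $\ln^6L\le D<L$. The mean density of the slit tends to its hard-wall value $1/2$ if $\epsilon L^2\to0$. It exceeds $1/2+c$ if $\epsilon L^2\ge D^C$.*

By (6), any attraction at all makes $\theta<180^\circ$, yet $\cos\theta$ reaches $-1$ with zero slope. This is the criterion for critical drying used in [1]. By (7), the vapor film has a thickness between $c\ln(1/\epsilon)$ and $C\ln^5(1/\epsilon)$. The surface exponents are therefore $\alpha_s=1$ and $\beta_s=0$. Taking $D$ to be a power of $\ln L$ in (iv), the interface detaches at $\epsilon=L^{-2}$ up to logarithms. This is the finite-size shift $L^{-1/\nu_\parallel}$ with $\nu_\parallel=1/2$.

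We turn to the proof. Write $\|g\|=\sum_z|g_z|$, which is at most $\epsilon$ for (3), and let $e_z$ be the unit field on layer $z$. Each $F$ is convex in $g$ and changes by at most $\|g\|$ when $g$ is added. For $L\to\infty$ it is independent of the lateral boundary conditions. We use the FKG inequality [14] throughout. It implies that raising fields or boundary spins raises the average of any increasing function, and that two states ordered in this way can be coupled so that their spins are ordered site by site.

A first consequence is that

$$F_D^{-+}(g)-F_D^{++}(g)\ge-\tau_\ell\qquad\text{if }g_z=0\text{ for }z\le\ell\le D. \tag{9}$$

Indeed, $Z^{-+}/Z^{++}$ is the $++$ average of the decreasing function $\exp(-2J\sum_{z(x)=1}\sigma_x)$. Freezing all layers above $\ell$ to $+1$ lowers this average to $e^{-L^2\tau_\ell}$. Setting $g=0$ shows that $\tau_D$ is nonincreasing in $D$.

The difference $\tau_\ell-\gamma_{vl}$ is the cost of holding the interface within $\ell$ layers. A weak wall offers a gain of order $\epsilon/\ell^2$, so we must show that the cost decays faster than $\ell^{-2}$. This is our central estimate.

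**Proposition.** *There is a constant $C$ such that, if $R\ge C$ is an integer dividing $L$ and $D\ge C\ln^5R$, then*

$$\tau_{D-1}-\tau_D\le D^C/R^2. \tag{10}$$

The proof is in the Supplementary Material below. Choosing $R=\lfloor\exp[(D/C)^{1/5}]\rfloor$, letting $L\to\infty$ and summing over $D>\ell$ gives

$$0\le\tau_\ell-\gamma_{vl}\le Ce^{-c\ell^{1/5}}. \tag{11}$$

We first derive the lower bounds. For $z\ge2$, switch off the field in every layer except $z$, which can only lower the density. Convexity and (9) then give

$$
\begin{aligned}
g_z\,m^{-+}(z;g)&\ge F_D^{-+}(g_ze_z)-F_D^{-+}(0)\\
&\ge F_D^{++}(g_ze_z)-F_D^{++}(0)-(\tau_{z-1}-\tau_D).
\end{aligned}\tag{12}
$$

For $L\to\infty$ we may evaluate $F^{++}$ with $+$ lateral boundaries. Every mean spin is then at least $m^*$, so $F_D^{++}(g_ze_z)-F_D^{++}(0)\ge g_zm^*$. Using (11) and $g_z\ge c\epsilon z^{-3}$ yields the lower bound in (7). For $z=1$ that bound is trivial.

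For the contact angle we must also control the vapor. Let $B(g)=F_D^{++}(g)-F_D^{--}(g)$, so that $B(0)=0$ and

$$\partial B/\partial g_z=m^{++}(z;g)-m^{--}(z;g)\in[0,2].$$

For $g\ge0$ this derivative is nonincreasing in $g_z$, by Lebowitz's inequality [15] as used in [8]. An infinite field on layer $z$ splits the slit in two, so $B(\infty e_z)=\tau_{z-1}+\tau_{D-z}$. In a field $t$ a mean spin is at least $\tanh(t-6J)\ge1-2e^{12J-2t}$. Integrating down from infinite field gives

$$B(te_z)\ge\tau_{z-1}+\tau_{D-z}-e^{12J-2t}.$$

Hence there is $t_0>0$, depending only on $T$, such that $B(t_0e_z)\ge\gamma_{vl}$ for $1<z<D$ and large $L$. If $g\ge0$ and $\|g\|\le\gamma_{vl}/4$, it follows that

$$\frac{\partial B}{\partial g_z}\ge\frac{B(g+t_0e_z)-B(g)}{t_0}\ge\frac{\gamma_{vl}-2\|g\|}{t_0}\ge\frac{\gamma_{vl}}{2t_0}. \tag{13}$$

Now let $g'$ be the wall field restricted to $\ell<z\le2\ell$. Since $\Phi_D$ increases with the fields, (9) gives $\Phi_D(g)\ge\Phi_D(g')\ge B(g')-\tau_\ell$. By (5), (11) and (13),

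$$\gamma_{vl}(1+\cos\theta)\ge c\epsilon/\ell^2-Ce^{-c\ell^{1/5}}.$$

Taking $\ell$ to be a large multiple of $\ln^5(1/\epsilon)$ proves the lower bound in (6).

For the upper bounds we show that weak attraction near the wall does less than displacing the wall by one layer. The method is that of Aizenman and Grimmett [16]. Lower the floor by one step and give the newly freed layer $0$ the field $\frac12\ln s$, with $0<s\le1$. The limit $s\to0$ restores the original wall, while $s=1$ is the displaced wall.

Consider two ordered states that differ only in frozen spins located in or above layer $z$. Let $\delta(y)\ge0$ be the difference of their mean spins at $y$. Below layer $z$, both states satisfy

$$\langle\sigma_y\rangle=\Big\langle\tanh\Big(g_{z(y)}+J\sum_{y'\sim y}\sigma_{y'}\Big)\Big\rangle.$$

Couple the states monotonically, use $\tanh'u\ge e^{-2|u|}$, and keep only the neighbor $y^+$ above $y$. This gives $\delta(y)\ge Je^{-12J-2|g_{z(y)}|}\delta(y^+)$. Suppose the fields in layers $1,\dots,z-1$ lie in $[0,\frac12]$. Iterating down a column, from $y$ in layer $z$ to $y_0$ in layer $0$, we obtain

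$$\delta(y)\le\kappa^z\,\delta(y_0)/s. \tag{14}$$

A related layer-to-layer inequality appears in [17].

Suppose now that $g\geq0$ and $2\sum_{z\le k}\kappa^zg_z\le1$. Raise $s$ from $0$ to $1$ while multiplying $g_1,\dots,g_k$ by $1-s$. Apply (14) to the two choices of ceiling, writing $\delta_z$ for the difference in layer $z$. Then

$$\frac{d\Phi}{ds}=\frac{\delta_0}{2s}-\sum_{z=1}^{k}g_z\delta_z\ge0.$$

At $s=1$ we have a slit of $D+1$ layers in which only the tail of $g$ survives. Therefore

$$\Phi_D(g)\le-\tau_{D+1}+2\sum_{z>k}g_z. \tag{15}$$

For the wall (3) we may take $k=\lfloor\ln[1/(2\epsilon)]/\ln\kappa\rfloor$, since $\sum_zv(z)<2$. Thus $\gamma_{vl}(1+\cos\theta)\le\epsilon/(2k^2)$, which completes (i).

To bound the density from above, put $t=\kappa^{-z}/2$. By (15), $\Phi_D(te_z)-\Phi_D(0)\le\tau_D-\tau_{D+1}$, which vanishes in the thermodynamic limit.

Next take a box with $-$ spins on all six faces and the field $t'e_z$, where $0\le t'\le t$. For $x$ in layer $z$, $\mathrm{Cov}(\sigma_x,\sigma_y)$ is proportional to $\delta(y)$ for the two states with $\sigma_x$ frozen to $\pm1$. By (14), the same deformation in $s$ therefore raises $\langle\sigma_x\rangle$. It ends in a field-free box with $-$ boundaries, where $\langle\sigma_x\rangle\le-m^*$. Integrating over $t'$ gives $F^{--}(te_z)-F^{--}(0)\le-m^*t$ for $L\to\infty$.

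Adding these two estimates shows that $F^{-+}$ obeys the same bound in the thermodynamic limit. For the wall field $g$, convexity now gives

$$t\,m^{-+}(z;g)\le F^{-+}(g+te_z)-F^{-+}(g)\le-m^*t+2\|g\|.$$

Hence $\rho(z)\le\rho_v+\epsilon/t$, which completes (ii).

The compressibility follows from the profile. Let $G(z,z')$ be the covariance of the occupancy of a site in layer $z$ with the particle number of layer $z'$. It is symmetric and nonnegative, and

$$\chi(z)=\sum_{z'}G(z,z'),\qquad \frac{\partial\rho(z)}{\partial\epsilon}=\sum_{z'}v(z')G(z,z').$$

Since $v\le1$ and $\sum_z v(z)<2$,

$$\frac{\partial\rho(z)}{\partial\epsilon}\le\chi(z),\qquad\sum_{z\le k}\frac{\partial\rho(z)}{\partial\epsilon}\le2\max_z\chi(z). \tag{16}$$

Integrate the second inequality from $\epsilon$ to $\epsilon_0$, with $k$ as chosen after (15). By (7) the left side gives at least $(\rho_l-\rho_v)k-C(\epsilon_0)$, which proves (8).

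For a single layer, (7) shows that $\rho(z)$ rises by at least $(\rho_l-\rho_v)/2$ between the wall strengths $c\kappa^{-z}$ and $Ce^{-cz^{1/5}}$. This interval has length at most $Cz$ in $\ln\epsilon'$. By the first inequality in (16), $\epsilon'\chi(z;\epsilon')\ge c/z$ somewhere within it. This completes (iii).

Finally we consider finite slits. At $\epsilon=0$ the mean density is $1/2$ by symmetry. The wall changes the probability of any configuration by a factor between $e^{-2\epsilon L^2}$ and $e^{2\epsilon L^2}$, which proves the first half of (iv).

For the second half, use (10) with $R=L$ in (12). By convexity of $F^{++}$, for $z\ge C\ln^5L$,

$$m^{-+}(z;g)\ge m^{++}(z;0)-D^{C}/(\epsilon L^2). \tag{17}$$

Bodineau's theorem [18] provides a width $w$ such that $\langle\sigma_0\sigma_y\rangle\ge c$ throughout the free-boundary slab $[-w,w]\times[-N,N]^2$, uniformly in $N$. Stand such a slab vertically, centered in layer $z$ and reaching the nearer of layers $1$ and $D$. Griffiths' inequalities give $m^{++}(z;0)\ge c\tanh J$. The last term of (17) is negligible once $\epsilon L^2$ exceeds a higher power of $D$. The excluded layers form a vanishing fraction of the slit, so (iv) follows. ∎

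In summary, the critical drying proposed in [1] is a theorem for the lattice gas at every $T<T_c$, and the location and exponents predicted in [3,4] are exact for $\alpha_s$, $\beta_s$ and the finite-size shift. Result (iv) suggests that the larger simulation estimate of $\nu_\parallel$ is preasymptotic, although those simulations used a different fluid and a different criterion for detachment.

Some questions remain open. The proof uses monotonicity and reflection positivity, so it does not cover SPC/E water itself. The upper bound in (6) has exactly the form (2), but the lower bound misses it by a power of the logarithm; exponential decay in (11) would close this gap. We have not determined the decay rate of lateral correlations. Nor does (iii) bound $\chi$ at every $\epsilon$: it allows for the finite layering jumps expected below the roughening temperature.

## Supplementary Material

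Here we prove the Proposition. Its first ingredient is Gaussian domination [19], applied with each vertical column regarded as a single vector spin. Jiang and Lang [17] recently used this device to prove that Ising interfaces are rigid in four or more dimensions. In three dimensions it leaves a logarithm. We combine it with a weak biasing field and a cutting argument, related to the minimal section method [20], to obtain a free-energy bound.

We use the random-cluster representation [21], with $p=1-e^{-2J}$ and cluster weight $2$. Let $\Lambda_K(x)$ be the cube of side $2K+1$ centered at $x$. Write $x\leftrightarrow\partial\Lambda_K$ if open bonds join $x$ to its boundary. Diameters are measured in the maximum norm. We need three published results, the last two for large $K$.

**(a) Gaussian domination [19].** For arbitrary layer fields, and any real $u_x$ summing to zero in each layer,

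$$\ln\Big\langle\exp\sum_xu_x\sigma_x\Big\rangle\le\frac1{2J}\sum_z\big(u_z,(-\nabla^2)^{-1}u_z\big).$$

Here $u_z$ is the restriction of $u$ to layer $z$, and $\nabla^2$ is the Laplacian of the $L\times L$ torus.

**(b) Coarse graining [18,22].** Call $x$ *good* if the bonds within $\Lambda_{2K}(x)$ form exactly one cluster of diameter at least $K$, and this cluster contains at least a fraction $m^*/2$ of $\Lambda_K(x)$. In zero field, with any boundary condition on $\Lambda_{4K}(x)$, the site is bad with probability at most $e^{-c_1K}$, where $c_1>0$.

**(c) Mixing [23].** In zero field, with any boundary condition on $\Lambda_{2K}(x)$, the probability of $x\leftrightarrow\partial\Lambda_K$ is within $e^{-cK}$ of $m^*$. For free and wired boundaries this is Corollary 1.4 of [23], combined with the exponential tail for finite clusters quoted there. Other boundary conditions lie between these two.

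Set

$$K=\lceil C_0\ln^2R\rceil,\qquad h=R^{-2},\qquad V=DL^2.$$

We choose $C_0$ large, and then the constant of the Proposition larger still. The symbol $\eta$ denotes any error bounded by $D^CR^{-2}$. Let $P$ and $E$ denote probability and expectation for the joint spin-bond measure of the $-+$ slit in the uniform field $-h$.

Let $\phi$ be the zero-field bond measure with floor and ceiling wired together. Let $\mathcal A$ be the event that no open path joins them. The bond marginal of $P$ is proportional to $\phi\,1_{\mathcal A}W$, where

$$W=e^{h|\mathcal B|-h|\mathcal C|}\prod_{Q}\cosh(h|Q|),\qquad e^{-hV}\le W\le e^{hV}. \tag{S1}$$

Here $\mathcal B$ and $\mathcal C$ are the sets of slit sites joined to the floor and the ceiling, and $Q$ runs over the other clusters. Given the bonds, these other clusters carry independent signs with mean $-\tanh(h|Q|)$.

*Step 1. Cubes in the lower half are rarely liquid.* Suppose $\Lambda_K(x)$ lies within layers $1,\dots,\lfloor D/2\rfloor$, and let $\bar\sigma_x$ be its average spin. We claim that

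$$P(\bar\sigma_x\ge m^*/6)\le\eta. \tag{S2}$$

Tile the band of $n=2K+1$ layers containing this cube with $R\times R\times n$ blocks, one of which contains the cube. Let $M_j$ be the total spin of block $j$.

In zero field the profile $m^{-+}(z;0)$ is antisymmetric about the midplane. It is also nondecreasing, because shifting both floor and ceiling downward raises the state. Hence $\langle M_j\rangle_0\le0$. Now apply the field $-h$ to the band alone. The FKG and Jensen inequalities give

$$\prod_j\langle e^{hM_j}\rangle_{\rm band}\le\langle e^{h\sum_jM_j}\rangle_{\rm band}=1/\langle e^{-h\sum_jM_j}\rangle_0\le1.$$

The factors on the left are equal, and extending the field to the other layers lowers them. Thus $Ee^{hM_j}\le1$. The average spin $\bar\sigma_{\rm bl}$ of the block containing our cube therefore satisfies

$$P(\bar\sigma_{\rm bl}\ge m^*/12)\le e^{-nm^*/12}\le\eta.$$

Next apply (a) with $\sum_yu_y\sigma_y=\lambda(\bar\sigma_x-\bar\sigma_{\rm bl})$. In each of the $n$ layers, $u_z$ is $\lambda/n$ times a difference of two probability measures on an $R\times R$ square. The effective resistance between any two points of that square is at most $C\ln R$. By convexity of the quadratic form, the right side of (a) is at most $C\lambda^2\ln R/n$. Optimizing over $\lambda$ gives

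$$P(\bar\sigma_x-\bar\sigma_{\rm bl}\ge m^*/12)\le e^{-cK/\ln R}\le\eta,$$

for $C_0$ large. This proves (S2).

*Step 2. Long liquid clusters require bad sites.* For $x$ in layer $z$, define

$$a(z)=P(\sigma_x=+1,\ x\leftrightarrow\partial\Lambda_K),\qquad q(z)=P(x\text{ is bad}).$$

Suppose that $x$ is good, $x\leftrightarrow\partial\Lambda_K$ and $\sigma_x=+1$. The large cluster in (b) then has sign $+$. Every other site of $\Lambda_K(x)$ lies in a cluster of diameter less than $K$. Such a cluster cannot reach the boundary of $\Lambda_{2K}(x)$, so it has at most $K^3$ sites and its mean sign is at least $-hK^3$.

Given the bonds and $\sigma_x$, the mean of $\bar\sigma_x$ is therefore at least $m^*/2-hK^3\ge m^*/3$. Since $\bar\sigma_x\le1$, the conditional probability of $\bar\sigma_x\ge m^*/6$ is at least $m^*/6$. By (S2),

$$a(z)\le q(z)+\eta,\qquad 4K<z\le D/2-K. \tag{S3}$$

*Step 3. Liquid fingers die out toward the floor.* Fix $4K<z\le D/2$. Let $\xi$ be the state of all bonds with both ends at height $z$ or above. Let $S$ be the set of sites in layer $z$ that $\xi$ joins to the ceiling. Then $E|S|\le a(z)L^2$.

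Closing the $|S|$ bonds immediately below $S$ enforces $\mathcal A$. Each bond is closed with conditional probability at least $1-p$, so $\phi(\mathcal A\,|\,\xi)\ge e^{-2J|S|}$. By (S1), for bond events,

$$P(\,\cdot\,|\,\xi)\le e^{2J|S|+2hV}\phi(\,\cdot\,|\,\xi). \tag{S4}$$

Partition the sites with heights $4K<z'<z-4K$ into at most $CK^3$ classes, so that the cubes $\Lambda_{4K}$ within each class are disjoint. Let $N$ count the bad sites in one class, and put $\lambda=c_1K/2$. Repeated use of (b) gives $\ln\phi(e^{\lambda N}|\,\xi)\le Ve^{-\lambda}$. Jensen's inequality and (S4) then give

$$\lambda\,EN\le2Ja(z)L^2+2hV+Ve^{-\lambda}.$$

Sum over the classes and use (S3). With $A(y)=\sum_{4K<z'\le y}a(z')$, the result is

$$A(z-4K-1)\le C_1K^2a(z)+\eta.$$

Average this over the $r=\lceil2C_1K^2\rceil$ values $y+4K<z\le y+4K+r$. Since $A$ is nondecreasing,

$$A(y)\le\tfrac12A(y+4K+r)+\eta.$$

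Starting from $y=\lfloor D/4\rfloor$, we can iterate at least $cD/K^2$ times before reaching $D/2$. Using $A\le D$ and $D\ge C\ln^5R$, we find

$$a(z)\le D\,2^{-cD/K^2}+\eta\le\eta,\qquad 4K<z\le D/4. \tag{S5}$$

*Step 4. One layer has the density of the vapor.* Let $x$ lie in layer $z_*=7K$. By (S5), $\mathcal C$ meets $\Lambda_{2K}(x)$ with probability at most $\eta$. Whether it does so is determined by the bonds outside this cube.

When it does not, the bonds inside the cube affect neither $\mathcal C$ nor $\mathcal A$. Moreover $W$ is increasing in these bonds, because $\cosh(u+u')\ge\cosh u\cosh u'$ and $e^u\ge\cosh u$ for $u,u'\ge0$. The FKG inequality and (c) therefore give $P(x\leftrightarrow\partial\Lambda_K)\ge m^*-\eta$.

If $x$ is not joined to $\partial\Lambda_K$, its mean sign is nonpositive. Consequently

$$E\sigma_x\le2a(z_*)-P(x\leftrightarrow\partial\Lambda_K)\le-m^*+\eta. \tag{S6}$$

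Let $E'$ denote the average in the $--$ slit with field $-h$ and with layer $1$ frozen to $-1$. This state lies below $P$. It lies above the state of $\Lambda_{2K}(x)$ with $-$ boundary spins and the same field. In that cube the field changes $\langle\sigma_x\rangle$ by $O(hK^3)$, so (c) gives

$$E'\sigma_x\ge-m^*-\eta. \tag{S7}$$

*Step 5. Raising the floor costs little.* Let $e^{U(\psi)}$ be the zero-field probability that layer $1$ is empty, given the spin configuration $\psi$ of layer $z_*$. It does not depend on the ceiling. It is a ratio of two partition functions with boundary condition $\psi$, so flipping one spin of $\psi$ changes $U$ by at most $4J$.

Emptying layer $1$ produces a slit of width $D-1$. Hence

$$L^2(\tau_{D-1}-\tau_D)=\ln\langle e^U\rangle_0^{--}-\ln\langle e^U\rangle_0^{-+}=-\ln\langle e^{-U}\rangle_0'-\ln\langle e^U\rangle_0^{-+},$$

where the prime again denotes the $--$ slit with layer $1$ empty. Switching on the field $-h$ changes each logarithm by at most $2hV$. Jensen's inequality then gives

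$$L^2(\tau_{D-1}-\tau_D)\le E'U-EU+4hV.$$

Couple the two states monotonically. By (S6) and (S7), the expected number of disagreements in layer $z_*$ is at most $\eta L^2$, so $E'U-EU\le4J\eta L^2$. Since $hV=DL^2/R^2$, this proves (10). ∎
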